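\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\ba}{\mathbf a}
\newcommand{\Aut}{\operatorname{Aut}}

\title[$S_3\times S_3$-sextic fields]
{Malle's conjecture for $S_3\times S_3$-sextic fields and for $S_3\times S_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Malle's conjecture over $\Q$ for sextic fields with Galois group $S_3\times S_3$, with an explicit leading constant. We also prove it for the groups $S_3\times S_n$ in degree $3n$, where $n=3,4,5$.
\end{abstract}

\maketitle

\section{Statement}

The group $G=S_3\times S_3$ has a unique faithful transitive action of degree six, labelled 6T9: it acts on $S_3$ by left and right multiplication. Let $N_6(X)$ be the number of isomorphism classes of sextic fields with Galois group $G$ and absolute discriminant at most $X$. Malle's conjecture \cite{malle} predicts that $N_6(X)\sim cX^{1/2}\log X$.

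There are twelve solvable transitive groups of degree six, and an asymptotic formula is known for ten of them. This is the work of Wright \cite{wright}, Belabas--Fouvry \cite{befo}, Bhargava--Wood \cite{bhwo}, Kl\"uners \cite{klu}, Masri--Thorne--Tsai--Wang \cite{mttw}, Alberts--Lemke Oliver--Wang--Wood \cite{alww} and, most recently, Yuan \cite{yuan}. To our knowledge the other two, $G$ and $C_3^2\rtimes C_4$, have remained open. We settle the case of $G$.

For a place $v$ and a pair $\chi=(\chi_1,\chi_2)$ of characters $G_{\Q_v}\to\{\pm1\}$, put
\[
\mu_v(\chi)=\frac19\sum_\varphi\Delta(\varphi)^{-1/2}.
\]
Here $\varphi$ runs over the homomorphisms $G_{\Q_v}\to G$ whose two sign characters are $\chi_1,\chi_2$, and $\Delta(\varphi)$ is the discriminant of the associated sextic algebra, taken to be a power of $p$ if $v=p$ and $1$ if $v=\infty$. For a quadratic Dirichlet character $\psi$ put $\mu_v(\psi)=\frac12\sum_{\chi_1\chi_2=\psi_v}\mu_v(\chi)$, and define
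\begin{align*}
c(\psi)&=L(1,\psi)\,\mu_\infty(\psi)\prod_p\Big(1-\frac1p\Big)^2\Big(1-\frac{\psi(p)}p\Big)\mu_p(\psi),\\
c'(\psi)&=L(1,\psi)^2\mu_\infty(\chi_{-3},\chi_{-3}\psi)\prod_p\Big(1-\frac1p\Big)^2\Big(1-\frac{\psi(p)}p\Big)^2\mu_p(\chi_{-3},\chi_{-3}\psi).
\end{align*}

\begin{thm}\label{thm:sextic}
There is an absolute constant $C$ such that
\[
N_6(X)=\Big(\frac1{16}\sum_{\psi\ne1}c(\psi)+\frac1{24}\sum_{\psi\neq1,\chi_{-3}}c'(\psi)\Big)X^{1/2}\log X+O\big(X^{1/2}(\log\log X)^C\big).
\]
The sums are over primitive quadratic characters. They converge, and their terms are positive.
\end{thm}

We can also treat the product actions. Let $N_{3n}(X)$ count in the same way the fields of degree $3n$ with Galois group $S_3\times S_n\subset S_{3n}$.

\begin{thm}\label{thm:product}
There are positive constants $C_{3n}$, given in \eqref{eq:C9} and \eqref{eq:C3n}, such that
\[
N_9(X)\sim C_9X^{1/3}\log X,\qquad N_{12}(X)\sim C_{12}X^{1/3},\qquad N_{15}(X)\sim C_{15}X^{1/3}.
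\]
\end{thm}

These are the orders of growth predicted by Malle. In the earlier results on products with a symmetric group, the other factor is abelian \cite{wang,mttw} or nilpotent \cite{mira}.

Following the treatment of Galois sextic fields in \cite{befo,bhwo,tts}, we pass to cubic fields, compare discriminants prime by prime, and add up estimates that are uniform in the ramification. For Theorem \ref{thm:sextic} we fix the two quadratic resolvents and apply Poisson summation, as in \cite{ao}. A zero density estimate then controls the dual terms, and the average residue is computed from short sums. Yuan \cite{yuan} uses these two steps for the group 6T7. For Theorem \ref{thm:product} we use Wang's truncated discriminants \cite{wang}.

The number of dual terms is essentially a product of two $3$-torsion class numbers. In Theorem \ref{thm:sextic} we cannot afford to lose even a factor $\log X$ in its average, so the pointwise bound $|\mathrm{Cl}(d)[3]|\ll|d|^\epsilon$ would not be enough. We use the second moment bound of Theorem \ref{thm:moment}. Pagano has announced the sharper bound $O(X)$ for this moment, in a preprint that we know only through \cite[Remark 7.1]{tame}. We therefore claim no novelty for the statement of Theorem \ref{thm:moment}. We prove it in full so that our results do not depend on that announcement.

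Throughout, $X$ is large, $\cL=\log\log X$, $s=\sigma+it$, and $\omega(k)$ is the number of prime factors of $k$. The constant $C$ may change from line to line.

\section{Proof of Theorem \ref{thm:sextic}}\label{sec:sextic}

The subgroups of order $6$ in $G$ with trivial core are the conjugates of the diagonal. So the fields counted by $N_6$, like those counted by $N_9$, correspond bijectively to unordered pairs of non-Galois cubic fields with different quadratic resolvents. The discriminants compare as follows.

\begin{lem}\label{lem:disc}
Write $t$ for any transposition and $c$ for any $3$-cycle. The exponent of a prime $p\ge5$ in the discriminant is determined by a generator of inertia, up to the order of the two factors:
\[
\begin{array}{c|ccccc}
&(t,t)&(t,1)&(c,c)&(c,1)&(t,c)\\ \hline
\text{degree }6&2&3&2&4&5\\
\text{degree }9&4&3&6&6&7
\end{array}
\]
\end{lem}

\begin{proof}
The ramification is tame, so the exponent is the degree minus the number of cycles.
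\end{proof}

Let $\chi=(\chi_1,\chi_2)$ be a pair of quadratic characters of $G_\Q$ such that $\chi_1$, $\chi_2$ and $\psi=\chi_1\chi_2$ are nontrivial. Let $d$ be the product of the primes $p\geq 5$ ramified in both $\chi_i$, and $e_i$ the product of those ramified in $\chi_i$ alone. Put
\[
e=e_1e_2,\qquad H(\chi)=de^{3/2},\qquad T_\chi=\F_3(\chi_1)\oplus\F_3(\chi_2).
\]
There are $O(1)$ pairs $\chi$ with given $d,e_1,e_2$, and $e$ depends only on $\psi$.

A class $x=(x_1,x_2)\in H^1(\Q,T_\chi)$ defines a homomorphism $G_\Q\to G$ up to conjugacy. Write the absolute discriminant of its sextic algebra as $H(\chi)^2m(x)^2$, with $m(x)=\prod_pm_p(x)$. By Lemma \ref{lem:disc}, for $p\ge5$ we have
\[
m_p(x)=\begin{cases}
1&\text{if $x$ is unramified at $p$},\\
p^2&\text{if $p\nmid e$ and exactly one $x_i$ is ramified at $p$},\\
p&\text{otherwise}.
\end{cases}
\]
The factors $m_2,m_3\ge1$ take finitely many values. Let $N_\chi(Y)$ be the number of $x$ with $m(x)\le Y$, and let $N_\chi^0(Y)$ count those with $x_1=0$ or $x_2=0$. A cubic field with resolvent $\chi_i$ corresponds to a pair $\pm x_i\ne0$. Hence, with $Z=X^{1/2}$,
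\begin{equation}\label{eq:fibres}
8N_6(X)=\sum_{H(\chi)\le Z}(N_\chi-N^0_\chi)\big(Z/H(\chi)\big).
\end{equation}

Write $h(\chi_i)$ for the order of the $3$-torsion of the class group of the quadratic field of $\chi_i$, and put $h(\chi)=h(\chi_1)h(\chi_2)$. By class field theory,
\begin{equation}\label{eq:cft}
\#\{x_i\in H^1(\Q,\F_3(\chi_i))\text{ unramified outside }6f\}\ll3^{\omega(f)}h(\chi_i).
\end{equation}
We use Scholz's reflection theorem $h(\chi_i\chi_{-3})\asymp h(\chi_i)$, the bound $h(\chi_i)\ll(de_i)^{1/3+\epsilon}$ of Ellenberg and Venkatesh \cite{ev}, and the following estimate.

\begin{thm}\label{thm:moment}
The sum of $|\mathrm{Cl}(F)[3]|^2$ over the quadratic fields $F$ of absolute discriminant at most $X$ is $O(X\cL^C)$.
\end{thm}

Its proof is deferred to Section \ref{sec:moment}. Put $\eta=1/\cL$. Splitting the primes at $\log X$ shows that for fixed $b\geq0$ and $k\le X^{O(1)}$,
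\begin{equation}\label{eq:primes}
\prod_{p\mid k}(1+p^{-1+b\eta})\ll\cL^{C}.
\end{equation}

\begin{lem}\label{lem:average}
For fixed $a\ge0$ and $1\le U\le Z$, we have $\sum_{H(\chi)\le U}e^{a\eta}h(\chi)\ll U\cL^C$.
\end{lem}

\begin{proof}
Restrict to $E_i\le e_i<2E_i$, so that $d\le D=U(E_1E_2)^{-3/2}$. Let $b=2a+2$. By \eqref{eq:primes} and Rankin's trick, the integer $de_1$ has $\ll E_1^{1-b\eta}\cL^C$ divisors below $2E_1$. Theorem \ref{thm:moment} therefore gives
\[
\sum_\chi h(\chi_1)^2\ll E_2\cdot E_1^{1-b\eta}\cdot DE_1\cL^C
\]
in this range, and the same holds with the indices exchanged. By Cauchy's inequality $\sum h(\chi)\ll U(E_1E_2)^{-(a+1)\eta}\cL^C$. After multiplying by $e^{a\eta}$, the sum over powers of two $E_1,E_2$ costs a factor $O(\eta^{-2})$.
\end{proof}

By \eqref{eq:cft}, \eqref{eq:primes} and Rankin's trick,
\begin{equation}\label{eq:degenerate}
N_\chi^0(Y)\ll h(\chi)Y^{1-\eta}\prod_{p\mid e}(1+3p^{-1+\eta})\prod_p(1+3p^{-2+2\eta})\ll h(\chi)\cL^CY^{1-\eta}.
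\end{equation}
So by Lemma \ref{lem:average} the terms $N^0_\chi$ contribute $O(Z\cL^C)$ to \eqref{eq:fibres}.

\subsection*{Poisson summation}
Put $\chi_i^*=\chi_i\chi_{-3}$, so that the Cartier dual of $T_\chi$ is $T_\chi^*=\F_3(\chi_1^*)\oplus\F_3(\chi_2^*)$. Call $\chi$ \emph{special} if one of the $\chi_i^*$ is trivial. The Poisson formula attached to Poitou--Tate duality \cite{ao} states that, for $\sigma>1$,
\begin{equation}\label{eq:poisson}
\sum_xm(x)^{-s}=\frac1{|H^0(\Q,T_\chi^*)|}\sum_{y\in H^1(\Q,T^*_\chi)}F_{\chi,y}(s),
\end{equation}
where $F_{\chi,y}=\prod_vF_v$ and
\[
F_v(s)=\frac1{|H^0(\Q_v,T_\chi)|}\sum_{x\in H^1(\Q_v,T_\chi)}\langle x,y\rangle_v\,m_v(x)^{-s}.
\]
Here $\langle\ ,\ \rangle_v$ is the Tate pairing with values in $\C^\times$, and $m_\infty=1$. The first factor in \eqref{eq:poisson} is $1/3$ if $\chi$ is special and $1$ otherwise. The number of local cocycles is $9|H^1|/|H^0|$. So for $y=0$, the value $F_v(1)$ is $\mu_v(\chi)$ times the $v$-part of $H(\chi)$.

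Let $p\ge5$. The function $m_p$ is invariant under translation by unramified classes, so $F_p=0$ unless $y$ is unramified at $p$. By \eqref{eq:cft} and reflection, only $O(h(\chi))$ classes $y$ contribute, and from now on we consider only these.

The pair $(\chi_i^*,y_i)$ defines a homomorphism $G_\Q\to S_3$. Let $\rho_i$ be its composite with the two-dimensional representation. The group $H^1/H^1_{\rm ur}$ of $\F_3(\chi_i)$ at $p$ has order $3$ if $\chi_i^*$ is trivial on $G_{\Q_p}$, and order $1$ otherwise. Let $\lambda_i\in\{2,-1,0\}$ be the sum of $\langle x_i,y_i\rangle_p$ over its nonzero elements. Then $\lambda_i=\operatorname{tr}\rho_i(\mathrm{Frob}_p)$ if $\chi_i$ is unramified at $p$, and $\lambda_i=0$ if not. We obtain
\begin{equation}\label{eq:local}
F_p(s)=\begin{cases}
1+\lambda_1\lambda_2p^{-s}+(\lambda_1+\lambda_2)p^{-2s}&p\nmid6e,\\
1+(\lambda_1+\lambda_2)p^{-s}&p\mid e.
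\end{cases}
\end{equation}
Thus $F_{\chi,y}(s)$ is $L(s,\rho_1\otimes\rho_2)$ times a function that is holomorphic and $\ll\prod_{p\mid de}(1+p^{-\sigma})^C$ for $\sigma\ge3/4$. The conductor of $\rho_1\otimes\rho_2$ is $\ll(de)^2$.

Since $\chi_1^*\ne\chi_2^*$, the trivial representation occurs in $\rho_1\otimes\rho_2$ only when $y=0$. In that case $\rho_1\otimes\rho_2=1+\chi_1^*+\chi_2^*+\psi$. Every irreducible constituent $\pi$ is induced from a character through at most two quadratic extensions, and so is cuspidal automorphic \cite{ac}. If $\chi$ is not special, every constituent other than $1$ and $\psi$ is ramified at all primes dividing $d$.

We pass from Dirichlet series to sums as follows. Suppose that $\sum c_mm^{-s}$ has nonnegative coefficients and converges for $\sigma>1$. Suppose that it continues to $\sigma\ge1-\theta$, where $0<\theta\le1/4$, with only a simple pole at $1$ of residue $r\ll K$, and that it is $\ll K(2+|t|)^{1/2}$ there for $|s-1|\ge\theta$. Then for $Y\ge1$,
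\begin{equation}\label{eq:tauber}
\sum_{m\le Y}c_m=rY+O(KY^{1-\theta/2}).
\end{equation}
Indeed, a contour shift gives $\sum_{m\le Y}c_m(Y-m)=rY^2/2+O(KY^{2-\theta})$, and one takes differences with steps $\pm\frac12Y^{1-\theta/2}$.

\subsection*{The special pairs}
There are two special pairs for each $\psi\ne1,\chi_{-3}$, and they have $d=1$. The series \eqref{eq:poisson} has a double pole at $1$ with leading coefficient $\frac13e^{3/2}c'(\psi)\ll e^\epsilon$. The argument for \eqref{eq:tauber}, with $\theta=1/100$ and the convexity bound, gives
\[
N_\chi(Y)=\tfrac13e^{3/2}c'(\psi)\,Y\log Y+O\big(e^{1/50}h(\chi)Y\big).
\]
As $h(\chi)\ll e^{1/3+\epsilon}$, the special pairs contribute
\begin{equation}\label{eq:special}
\frac23\sum_{\psi\neq1,\chi_{-3}}c'(\psi)\cdot Z\log Z+O(Z)
\end{equation}
to the sum of the $N_\chi$ in \eqref{eq:fibres}.

\subsection*{The remaining pairs}
Brumley, Thorner and Zaman \cite[\S1]{btz} proved the following. The $L$-functions of all cuspidal representations of $\mathrm{GL}_k/\Q$ with $k\le4$, central character of finite order and analytic conductor at most $Q$ have together $\ll(QT)^{C(1-\alpha)}$ zeros with $\sigma\ge\alpha$ and $|t|\le T$. Here $\frac12\le\alpha\le1$ and $T\ge1$.

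Call a nontrivial $\pi$ of conductor $q_\pi$ \emph{exceptional} if $L(s,\pi)$ has a zero with $\sigma\ge1-\delta$ and $|t|\le q_\pi+1$. We fix $\delta>0$ so small that there are $O(Q^{1/100})$ exceptional $\pi$ with $q_\pi\le Q$.

For every nontrivial constituent $\pi$, convexity gives
\[
L(s,\pi)\ll\cL^4\big(q_\pi(2+|t|)^4\big)^\eta\qquad(\sigma\ge1-\eta).
\]
Suppose that $\pi$ is not exceptional and $|t|\le q_\pi\le X^{O(1)}$. Consider $\log L(s,\pi)$ on discs centred at $1+\delta+it$. On the disc of radius $3\delta/2$ it is $O(\log X)$, by Borel--Carath\'eodory. On the disc of radius $\delta-\eta$ it is $O(\log\cL)$, by the Euler product. By the three circles theorem it is $\ll(\log\cL)(\log X)^{O(\eta)}\ll\log\cL$ on the disc of radius $\delta+\eta$. Using convexity for $|t|>q_\pi$, we see that $L(s,\pi)\ll\cL^C(2+|t|)^{5\eta}$ whenever $\sigma\ge1-\eta$.

Let $q(\chi)$ be the largest conductor of an exceptional constituent of any $\rho_1\otimes\rho_2$ attached to $\chi$, or $1$ if there is none. For $\chi$ not special with $H(\chi)\le Z$, let $r(\chi)$ be the residue of $F_{\chi,0}$ at $1$. Write $F_{\chi,0}(s)=\sum_mg_\chi(m)m^{-s}$. Then $0\le g_\chi(m)\ll4^{\omega(m^2)}$, and \eqref{eq:tauber} gives
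\begin{equation}\label{eq:fibre-estimate}
N_\chi(Y),\ \sum_{m\le Y}g_\chi(m)\ =\ r(\chi)Y+O\big(\cL^Ch(\chi)q(\chi)^{4\eta}\,Y^{1-\eta/2}\big).
\end{equation}

Let a prime on a sum mean that special pairs are omitted. We claim that
\begin{equation}\label{eq:weighted}
\sideset{}{'}\sum_{H(\chi)\le U}h(\chi)q(\chi)^{4\eta}\ll U\cL^C\qquad(1\le U\le Z).
\end{equation}
If $d\le e^{100}$, or if no constituent other than $\psi$ is exceptional, then $q(\chi)\ll e^{202}$ and Lemma \ref{lem:average} applies. Otherwise $d$ divides an exceptional conductor of size $O(U^3)$, and $e<U^{1/100}$. This leaves $O(U^{1/25})$ values of $d$, each with $O(U^{1/50})$ pairs $\chi$, and each term is $O(U^{3/4})$. The claim follows.

Put $V=\exp(\cL^3)$. We apply \eqref{eq:fibre-estimate} first with $Y=Z/H(\chi)$ and then with $Y=V$, and sum the errors dyadically using \eqref{eq:weighted}. This gives
\begin{equation}\label{eq:short}
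\sideset{}{'}\sum_{H(\chi)\le Z}N_\chi\big(Z/H(\chi)\big)=\frac ZV\sum_{m\le V}\ \sideset{}{'}\sum_{H(\chi)\le Z}\frac{g_\chi(m)}{de^{3/2}}+O(Z\cL^C).
\end{equation}

Fix $\psi$ and $m\le V$, and let $S$ be the set of places dividing $6em^2\infty$. Then $g_\chi(m)$ depends only on the components of $\chi_1$ at $S$. Prescribe these components, and let $d_p$ be the $p$-part of $d$. Counting squarefree integers in progressions, we find that the number of such $\chi_1$ with $d\le D$ is
\[
\frac D2\prod_{p\in S}\frac{1-p^{-1}}{2d_p}\prod_{p\notin S}(1-p^{-2})+O(eVD^{1/2}).
\]
Hence $\sum_{d\le D}g_\chi(m)=\gamma_\psi(m)D+O((eV)^2D^{1/2})$, where
\[
\sum_m\frac{\gamma_\psi(m)}{m^s}=\mu_\infty(\psi)\prod_p\Big(\frac{1-p^{-1}}2\sum_{\chi_1\chi_2=\psi_p}\frac{F_p(s)}{d_p}\Big)
\]
and the $F_p$ are formed with $y=0$. By \eqref{eq:local}, the factor at $p\nmid6e$ is
\[
(1-p^{-1})\big(1+p^{-1}+(1+\psi(p))p^{-s}+2p^{-2s}\big),
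\]
and the factor at $p\mid e$ is $2(1-p^{-1})(1+p^{-s})$. So the series is $\zeta(s)L(s,\psi)$ times a function that is $O(e^\epsilon)$ for $\sigma\ge3/4$. Its residue is $e^{3/2}c(\psi)\ll e^\epsilon$, and \eqref{eq:tauber} gives
\[
\frac1V\sum_{m\le V}\gamma_\psi(m)=e^{3/2}c(\psi)+O(e^{1/4}V^{-1/8}).
\]
In \eqref{eq:short} we bound the terms with $d\le(eV)^4$ trivially, using $\sum_{m\le V}g_\chi(m)\ll V\cL^9$. We evaluate the others by partial summation in $d$. The character $\psi$ then contributes
\[
c(\psi)Z\log Z+O(e^{-5/4}Z\cL^C).
\]
This is also true when $(eV)^4>Ze^{-3/2}$, since then $\log Z\ll\log(eV)$. We sum over $\psi$, add \eqref{eq:special}, and insert the result in \eqref{eq:fibres}. Since $Z\log Z=\frac12X^{1/2}\log X$, Theorem \ref{thm:sextic} follows. \qed

\section{Proof of Theorem \ref{thm:product}}

We write $\Delta$ for the absolute discriminant of an \'etale algebra over $\Q$ or $\Q_p$. We need the following facts about $S_n$-fields of degree $n\in\{3,4,5\}$.

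\begin{itemize}
\item[(a)] (Davenport--Heilbronn, Bhargava; see \cite{bsw}.) Prescribe the completions at finitely many primes. The number of such fields with $\Delta\le Y$ is asymptotic to
\[
\beta_nY\prod_p(1-p^{-1})\sum_A\frac1{|\Aut A|\,\Delta(A)}.
\]
Here $A$ runs over the permitted \'etale $\Q_p$-algebras of degree $n$, and $\beta_3=\frac13$, $\beta_4=\frac5{24}$, $\beta_5=\frac{13}{120}$.

\item[(b)] (\cite{scc,epw}.) There is $\delta>0$ such that, for squarefree $q$, the number of fields with $\Delta\le Y$ and $q\mid\Delta$ is $\ll q^{-1+\epsilon}Y+q^CY^{1-\delta}$.

\item[(c)] (\cite[\S4]{wang}.) For squarefree $q$, the number of quartic $S_4$-fields with $\Delta\le Y$ and splitting type $(1^21^2)$, $(2^2)$ or $(1^4)$ at every $p\mid q$ is $\ll q^{-2+\epsilon}Y$.
\end{itemize}

The fields counted by $N_{3n}$ are the algebras $K\otimes L$, where $K$ is an $S_3$-cubic field and $L$ is an $S_n$-field of degree $n$ with a different quadratic resolvent. The pair $(K,L)$ is unique, up to order when $n=3$. At each prime $p$,
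\[
\Delta(L_p)^3\le\Delta(K_p\otimes L_p)\le\Delta(K_p)^n\Delta(L_p)^3,
\]
with equality on the right unless $p$ ramifies in both fields. In this section $Z=X^{1/3}$.

\subsection*{The case $n=3$}
Let $P\ge3$. Define $\Delta^{(P)}(K,L)\ge\Delta(K\otimes L)$ by replacing the local discriminant with the upper bound above at all $p>P$. We apply (a) to each pair of specifications at the primes $p\le P$, and use partial summation. The number of ordered pairs with $\Delta^{(P)}\le X$ is then asymptotic to
\[
\frac19\prod_{p\le P}(1-p^{-1})^2\nu_p\prod_{p>P}(1-p^{-3})^2\cdot Z\log Z,\qquad
\nu_p=\sum_{A,A'}\frac{\Delta(A\otimes A')^{-1/3}}{|\Aut A|\,|\Aut A'|}.
\]
For $p\ge5$ we have $\nu_p=1+2p^{-1}+p^{-4/3}+3p^{-2}+2p^{-7/3}$.

We must bound the pairs with $\Delta(K\otimes L)\le X$ that have a common ramified prime greater than $P$. Attach $d,e_1,e_2$ to their resolvents $\chi_1,\chi_2$ as before. Let $f$ be the product of the primes $p\ge5$ that are totally ramified in $K$ or in $L$. Then $df>P$, and Lemma \ref{lem:disc} gives $(df)^{4/3}e_1e_2\le Z$. By \eqref{eq:cft}, there are $O(9^{\omega(f)}h(\chi))$ pairs with given $\chi$ and $f$.

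Let $S_d(E)=E^{-1}\sum h(\chi_1)$, summed over the $\chi_1$ whose conductor has prime-to-$6$ part $de_1$ with $e_1\le E$. We claim that, uniformly in $E\ge1$,
\begin{equation}\label{eq:Sd}
\sum_{d\le D}S_d(E)^2\ll D^{1+\epsilon}.
\end{equation}
If $E$ is at most a fixed power of $D$, this follows from Cauchy's inequality, the divisor bound and Theorem \ref{thm:moment}. For larger $E$, recall that $(h(\chi_1)-1)/2$ is the number of cubic fields with the same discriminant as $\chi_1$. So (b) gives $S_d(E)\ll D^\epsilon$, which proves the claim.

Fix $f$ and a range $D/2<d\le D$, and put $W=Z(Df)^{-4/3}$. The region $e_1e_2\ll W$ is covered by $O(\log Z)$ boxes $e_i\le E_i$ with $E_1E_2\ll W$. By \eqref{eq:Sd} and Cauchy's inequality, each box contributes $O(9^{\omega(f)}WD^{1+\epsilon})$. Summing over $f$ and over powers of two $D$ with $Df>P$ gives $O(P^{-1/4}Z\log Z)$.

The pairs with $\chi_1=\chi_2$ have $e=1$ and $df\le Z^{3/4}$. By Theorem \ref{thm:moment} there are $O(Z^{3/4+\epsilon})$ of them. Letting $X$ and then $P$ tend to infinity, we obtain the theorem for $n=3$, with
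\begin{equation}\label{eq:C9}
C_9=\frac1{54}\prod_p(1-p^{-1})^2\nu_p.
\end{equation}

\subsection*{The cases $n=4,5$}
Fix $K$. By (a), the fields $L$ with the same quadratic resolvent as $K$ have density zero, and the number of $L$ with $\Delta(K\otimes L)\le X$ is asymptotic to $Z$ times the term of $K$ in
\begin{equation}\label{eq:C3n}
C_{3n}=\sum_K\beta_n\prod_p(1-p^{-1})\sum_A\frac{\Delta(K_p\otimes A)^{-1/3}}{|\Aut A|}.
\end{equation}
Let $k$ be the product of the primes $p\ge5$ ramified in $K$. It suffices to show that the pairs with $k>P$ number $O(ZP^{-\delta'})$ for some $\delta'>0$; this also proves that \eqref{eq:C3n} converges. Chan and Koymans \cite{ck} proved that $|\mathrm{Cl}(F)[3]|\ll\Delta(F)^{0.32}$ for quadratic fields $F$. So by \eqref{eq:cft} there are $O(k^{0.33})$ fields $K$ with a given $k$.

Let $(g,g')$ generate inertia at a prime $p\mid k$. Counting cycles gives $\Delta(K_p\otimes L_p)=p^j\Delta(L_p)^3$. If $g$ is a transposition, $j$ is the number of cycles of $g'$ of odd length. If $g$ is a $3$-cycle, $j$ is twice the number of cycles of $g'$ of length prime to $3$. So $j\ge4$ if $g'=1$, and $j=0$ only if $n=4$ and $L$ has one of the splitting types in (c).

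Write $k=k_0k_1k_2$, where $k_0$ collects the primes with $g'=1$ and $k_2$ those with $j=0$. Restrict to $K_i\le k_i<2K_i$. Then
\[
\Delta(L)\le Y=ZK_0^{-4/3}K_1^{-1/3},\qquad k_1k_2\mid\Delta(L).
\]
Let $u(L)$ be the number of squarefree divisors of $\Delta(L)$ below $R=2K_1K_2$. We have $\sum_{\Delta(L)\le Y}u(L)^4\ll YR^\epsilon$. This follows from the divisor bound if $Y$ is at most a fixed power of $R$, and from (b) otherwise. By (c), only $O(YK_2^{-1+\epsilon})$ fields $L$ admit a value of $k_2$ in our range. By Cauchy's inequality there are $O(YK_2^{-1/2}R^\epsilon)$ triples $(L,k_1,k_2)$. The number of pairs $(K,L)$ is therefore
\[
\ll(K_0K_1K_2)^{0.33}K_0\cdot YK_2^{-1/2}R^\epsilon\ll Z(K_0K_1K_2)^{0.33-1/3+\epsilon}.
\]
Summing over powers of two with $K_0K_1K_2\gg P$ completes the proof. \qed

\section{Proof of Theorem \ref{thm:moment}}\label{sec:moment}

The notation of this section is independent of the preceding ones. By reflection and dyadic subdivision, it is enough to consider fundamental discriminants $d$ with $X/2<-d\le X$. An elementary abelian $3$-group of order $h$ has $(h-1)(h-3)/48$ subgroups of order $9$. So we must show that there are $O(X\cL^C)$ pairs $(d,\mathcal H)$ with $(\Z/3\Z)^2\cong\mathcal H\subset\mathrm{Cl}(d)$.

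In outline, we attach to each pair four integers $\ba$, a lattice of rank three, and a vector $b$. There are about $X$ choices for $\ba$. A packing argument at each place then shows that, on average, few lattices and vectors belong to the same $\ba$. We start from the correspondence between classes of order three and binary cubic forms, which goes back to Eisenstein (see \cite{hcl}).

\subsection*{The construction}
Let $\cO\subset\C$ be the maximal order of discriminant $d$, and put $[z]=(z-\bar z)/\sqrt d$, so that $[\cO]=\Z$. Take ideals $\mathfrak a_1,\mathfrak a_2$ whose classes generate $\mathcal H$, with $\mathfrak a_i^3=(\alpha_i)$. Put
\[
L_1=\alpha_1^{-1/3}\mathfrak a_1,\qquad L_2=\alpha_2^{-1/3}\mathfrak a_2,\qquad L_3=\bar L_1\bar L_2,\qquad L_4=L_1\bar L_2.
\]
These lattices have the same covolume as $\cO$, and they correspond to the four subgroups of order $3$ in $\mathcal H$. They satisfy $L_i^3=L_i\bar L_i=L_1L_2L_3=\cO$ and $L_4=L_2\bar L_3=L_3\bar L_1$.

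Let $(i,j,k)$ run over the cyclic permutations of $(1,2,3)$. For $x_i\in L_i$ and $\xi\in L_4$ we define the integers
\begin{gather*}
a_0=[x_1x_2x_3],\qquad a_i=[x_i^3],\qquad b_i=[\bar x_i^2x_jx_k],\qquad \ell_i(\xi)=[\xi\bar x_jx_k],\\
P_i=x_i\bar x_i,\qquad n=a_1a_2a_3,\qquad M=a_0^3-n,
\end{gather*}
and the ternary cubic form
\[
\Psi_\ba(z)=a_1z_1^3+a_2z_2^3+a_3z_3^3-3a_0z_1z_2z_3.
\]
For a suitably oriented basis $\xi_1,\xi_2$ of $L_4$ we have
\begin{equation}\label{eq:identities}
\ell(\xi_1)\times\ell(\xi_2)=b,\qquad\Psi_\ba(\ell(\xi))=M[\xi^3],\qquad MP_i=a_0b_i^2-a_ib_jb_k.
\end{equation}
These are checked by expanding in the $x_i,\bar x_i,\xi,\bar\xi$. For the first, use $[\xi_1\bar\xi_2]=\pm1$. In the second, the terms in $\xi^2\bar\xi$ and $\xi\bar\xi^2$ cancel. For the third, eliminate $c_i=[\bar x_ix_j^2x_k^2]$ from
\[
b_i^2=a_0^2P_i-a_ic_i,\qquad b_jb_k=a_ja_kP_i-a_0c_i.
\]

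\begin{lem}\label{lem:extend}
Let $R$ be the polynomial ring over $\Z$ in the six coordinates of $(x_1,x_2,x_3)\in L_1\times L_2\times L_3$. There is $z^0\in R^3$ with $b\cdot z^0=M$ such that $M$ divides
\[
\Psi_\ba\big(u_1\ell(\xi_1)+u_2\ell(\xi_2)+u_3z^0\big)
\]
in $R[u_1,u_2,u_3]$. The same holds if $\cO$ and all the $L_i$ are replaced by $\Z[\sqrt{-1}]$.
\end{lem}

\begin{proof}
Over $\C$, the $b_i$ are distinct irreducible binomials in the $x_i$ and $\bar x_i$. Moreover, no prime $p$ divides $b_1$ in $R$: if $x_1,x_2$ generate $L_1,L_2$ locally at $p$, then $\bar x_1^2x_2L_3$ has index prime to $p$ in $\cO$. So the $b_i$ have no common factor.

The ideal $I=(b_1,b_2,b_3)$ is generated by the maximal minors of a $2\times3$ matrix and has height at least $2$. By the Hilbert--Burch theorem it is perfect, so all its associated primes have height $2$. The $P_i$ are primitive forms in disjoint sets of variables, and hence generate an ideal of height $3$. Since $MP_i\in I$ for each $i$, it follows that $M\in I$. Write $M=b\cdot z^0$.

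Let $\mathbf e_i$ be the standard basis vectors. Then
\[
b_iz^0-M\mathbf e_i=\sum_{l}z^0_l(b_i\mathbf e_l-b_l\mathbf e_i),
\]
and this is an $R$-combination of $\ell(\xi_1)$ and $\ell(\xi_2)$, because $b$ is their cross product. By \eqref{eq:identities}, $M$ therefore divides $b_i^3$ times the stated polynomial, for each $i$. As the $b_i$ have no common factor, it divides the polynomial itself.
\end{proof}

Put $B=X^{1/4}$, and let $Bt_i$ be the length of a shortest nonzero vector of $L_i$. Every ordering of the four subgroups arises from some basis of $\mathcal H$, so we may assume that $t_1\le t_2\le t_3\le t_4\ll1$. Let $x_1,x_2$ be shortest vectors.

If $x_i\neq0$ then $a_i\ne0$. Otherwise the ideal $x_i\bar L_i$ would have a rational cube and so equal its conjugate, whereas its class has order $3$. The form $[x_3^3]$ is not a multiple of a cube, so $a_0M$ is a nonzero quartic form in $x_3$. Take a reduced basis $x',x''$ of $L_3$, and choose $x_3=x''+lx'$ with $0\le l\le4$ and $a_0M\neq0$. Then $|x_3|\asymp B/t_3$.

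Choose integral powers of two $s_i$ with $|x_i|\asymp Bs_i$, and put
\[
\tau=s_1s_2s_3,\qquad A_0=B\tau,\qquad A_i=Bs_i^3.
\]
Then $A_1A_2A_3=A_0^3$ and
\begin{equation}\label{eq:sizes}
0<|a_i|\ll A_i\quad(0\le i\le3),\qquad\tau\ll s_1\ll s_2\ll1\ll s_3\ll s_1^{-1},\qquad\tau\ll t_4\ll1.
\end{equation}
We fix $s_1,s_2,s_3$ until the last step of the proof.

Let $\Lambda\subset\Z^3$ be spanned by $\ell(\xi_1),\ell(\xi_2),z^0$. It has index $|M|$, and $\Phi=\Psi_\ba/M$ has integer coefficients on $\Lambda$. The cross products of vectors of $\Lambda$ form a lattice $\Gamma$ of index $M^2$, in which $b$ is primitive.

Let $\cD_\ba$ be the sextic dual to $\Phi$, normalized so that the binary cubic form $\Phi(u_1w_1+u_2w_2)$ has discriminant $-27\cD_\ba(w_1\times w_2)$. Then $27\cD_\ba$ has integer coefficients on $\Gamma$. The form $[\xi^3]$ on $L_4$ has discriminant $-27d$, so
\[
\cD_\ba(b)=d.
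\]
Hence $(\ba,b)$ determines $d$, and by \eqref{eq:identities} it determines the $P_i$. Each $x_i^3$ is then known up to two choices, and it determines the ideal $x_i\bar L_i$. So each $(\ba,b)$ comes from $O(1)$ pairs $(d,\mathcal H)$.

\subsection*{Two local estimates}
In the next two lemmas $v$ is any place, $|\cdot|=|\cdot|_v$, and the implied constants do not depend on $v$.

\begin{lem}\label{lem:rigid}
Let $(w_i)$ and $(w_i')$ be bases of $\Q_v^3$ with the same determinant and with $w_1\times w_2=w_1'\times w_2'$. Suppose that a cubic form $\Phi$ has coefficients in $\Z_p$ (if $v=p$) or of size $O(1)$ (if $v=\infty$) in both bases. Suppose that $g=\Phi(u_1w_1+u_2w_2)$ has discriminant $\Delta\ne0$. Then the matrix relating the bases has entries $O(|\Delta|^{-3/2})$. If $v=p$ and $p^2\nmid\Delta$, the two bases span the same lattice.
\end{lem}

\begin{proof}
In terms of the coefficients of $g$,
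\[
\Delta=g_1^2g_2^2-4g_0g_2^3-4g_1^3g_3-27g_0^2g_3^2+18g_0g_1g_2g_3.
\]
By the Cartan decomposition we may assume that $w_1'=\lambda w_1$ and $w_2'=\lambda^{-1}w_2$ with $|\lambda|\ge1$. Then $|g_0|\ll|\lambda|^{-3}$ and $|g_1|\ll|\lambda|^{-1}$, so $|\Delta|\ll|\lambda|^{-2}$.

Next, $w_3'-w_3=\mu w$, where $w$ is a vector of norm one in the coordinates $(u_1,u_2)$. Comparing the terms of $\Phi$ that are linear in the third variable shows that $\mu\,\partial_wg$ has coefficients $\ll|\lambda|^2$. Moving $w$ to the first basis vector by an isometry, we get $|3g_0|,|2g_1|,|g_2|\ll|\lambda^2/\mu|$. So $|\Delta|\ll|\lambda^2/\mu|^2$.

For finite $v$ all these inequalities hold with constant $1$. Both assertions follow.
\end{proof}

\begin{lem}\label{lem:volume}
Let $\ba\in\Q_v^4$ satisfy $|a_i|\ll1$ and $a_0nM\ne0$. Then
\[
\operatorname{vol}\{y\in\Q_v^3:|y_i|\ll1,\ |\cD_\ba(y)|\ll1\}\ll|M|^2\,\Theta_v(\ba),\qquad
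\Theta_v(\ba)=\frac{\log(2+|M|^{-1})}{|a_0^2nM|^{1/4}}.
\]
\end{lem}

\begin{proof}
Put $u=y_1y_2$, $s=a_2y_1^3+a_1y_2^3$ and $Q=a_0y_3^2-a_3u$. The vectors $(y_3,0,-y_1)$ and $(0,y_3,-y_2)$ have cross product $y_3y$. On their span, $\Psi_\ba$ has the coefficients
\[
g_0=a_1y_3^3-a_3y_1^3,\qquad3y_1Q,\qquad3y_2Q,\qquad g_3=a_2y_3^3-a_3y_2^3.
\]
Computing the discriminant gives
\[
a_3^2y_3^6M^4\cD_\ba(y)=(a_3g_0g_3-3a_3uQ^2-2Q^3)^2-4y_3^6MQ^3.
\]
Since $g_0g_3=a_1a_2y_3^6-a_3y_3^3s+a_3^2u^3$, this takes the form
\[
a_3^2M^4\cD_\ba(y)=(a_3^2s-s_0)^2-4MQ^3,
\]
where $s_0$ depends only on $\ba,u,y_3$. So for fixed $u$ and $y_3$, the variable $s$ lies in two discs of radius $\ll r=|M|^{7/2}|Q|^{-3/2}$.

Put $c=a_1a_2u^3$. For fixed $u$ the map $y_1\mapsto s$ is at most six-to-one, and
\[
dy_1\,dy_2=du\,\frac{dy_1}{|y_1|}=\frac{du\,ds}{|3|\,|s^2-4c|^{1/2}}.
\]
As $|s^2-4c|\gg|c|^{1/2}\min_\pm|s\pm2\sqrt c|$, the integral over $s$ is
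\[
\ll r^{1/2}|c|^{-1/4}=|M|^{7/4}|a_1a_2|^{-1/4}|uQ|^{-3/4}.
\]
The substitution $u=a_0y_3^2w/a_3$ gives $\int|uQ|^{-3/4}du\ll|a_0^2a_3|^{-1/4}|y_3|^{-1}$. We integrate this over $|M|^2\le|y_3|\ll1$. The part of the set with $|y_3|<|M|^2$ has volume $O(|M|^2)$.
\end{proof}

\subsection*{Packing}
Fix $\ba$. We first bound the number $\rho_p$ of lattices $\Lambda_p=\Lambda\otimes\Z_p$ that occur. If $p\nmid M$, then $\rho_p\le1$.

If $p\,\|\,M$, then $\Lambda_p$ is cut out by a linear factor of the nonzero form $\Psi_\ba\bmod p$, so $\rho_p\le3$. If also $p\nmid3a_1a_2$, then $a_1z_1^3+a_2z_2^3$ is separable modulo $p$. Distinct linear factors of $\Psi_\ba$ therefore stay distinct on $z_3=0$. Hence $\rho_p\le f(p)$, where $f$ is the multiplicative function with $f(p^l)=1$ for $l\ge2$ and
\[
f(p)=\begin{cases}\#\{z\bmod p:a_1z^3+a_2\equiv0\}&p\nmid3a_1a_2,\\3&p\mid3a_1a_2.\end{cases}
\]

If $p^2\mid M$, we attach to each $\Lambda_p$ a set of primitive vectors $y\in\Gamma_p$ of volume $\gg|M|_p^2$. For $p\ge7$ we take those with $p^2\nmid\cD_\ba(y)$. They have relative measure at least $1-6/p$, because $\cD_\ba(b)=d$ shows that the content of this sextic divides $p$. For $p\le5$ we take $b+p^5\Gamma_p$, on which $p^5\nmid27\cD_\ba(y)$. For each such $y$, the lattice $\Lambda_p$ has a basis of determinant $M$ with $w_1\times w_2=y$. By Lemma \ref{lem:rigid}, a given $y$ lies in $O(1)$ of these sets. So Lemma \ref{lem:volume} gives $\rho_p\ll\Theta_p(\ba)$.

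Now fix $\Lambda$ as well, and count the vectors $b$. We rescale by
\[
a_i=A_i\hat a_i,\qquad z_i=B\tau s_i^{-1}\hat z_i,\qquad y_i=B^2\tau s_i\hat y_i.
\]
This respects cross products. It gives $M=A_0^3\hat M$, $\Phi(z)=B\hat\Phi(\hat z)$ and $\cD_\ba(y)=X\cD_{\hat\ba}(\hat y)$, and $\hat\Lambda$ has covolume $\tau|\hat M|$. The rescaled quantities are given by the original formulas in the bounded variables $x_i/(Bs_i)$, with $[\,\cdot\,]$ replaced by $\kappa\operatorname{Im}(\cdot)$, where $\kappa=2B^2|d|^{-1/2}\asymp1$.

So the fixed polynomials of Lemma \ref{lem:extend} for $\Z[\sqrt{-1}]$ provide, for each $b$, a basis of bounded real vectors $w_1,w_2,w_3$ with the following properties. Its determinant is $\hat M$, it satisfies $w_1\times w_2=\hat b$, and $\hat\Phi$ has bounded coefficients in it. In the coordinates $w_1,w_2$, the image of $L_4$ is a lattice of covolume $1$ similar to $L_4$.

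Put $v_i=w_j\times w_k$. Let $U_b$ be the set of vectors whose coordinates in the basis $(v_i)$ are within a small constant of $(0,0,1)$. It is bounded, it has volume $\gg\hat M^2$, and $|\cD_{\hat\ba}|\asymp1$ on it. Each $y\in U_b$ becomes $w_1\times w_2$ after a bounded change of basis of determinant one. So if $U_{b'}$ meets $U_b$, Lemma \ref{lem:rigid} shows that $\hat b'$ has bounded coordinates in the basis $(v_i)$.

In these coordinates $v_3$ is primitive in $\hat\Gamma$, and $\hat\Gamma/\Z v_3$ has successive minima $\asymp\tau t_4$ and $\asymp\tau/t_4$. Both are $O(1)$ by \eqref{eq:sizes}, so there are $O(\tau^{-2})$ such $b'$. By Lemma \ref{lem:volume}, the number of $b$ is therefore $\ll\tau^{-2}\Theta_\infty(\hat\ba)$.

Let $S$ be the set of primes with $p^2\mid M$, and let a subscript $S$ denote the $S$-part of an integer. Put
\[
\mathbf A=\frac{A_0}{|a_0|}(a_0)_S,\qquad\mathbf N=\frac{A_0^3}{|n|}n_S,\qquad\mathbf M=\frac{A_0^3}{|M|}M_S.
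\]
Multiplying the local bounds, and using the weighted inequality of arithmetic and geometric means, we find that the number of pairs $(d,\mathcal H)$ with a given $\ba$ is
\begin{equation}\label{eq:weight}
\ll\tau^{-2}f(|M|)\,\mathbf A^{1/2}\mathbf N^{1/4}\mathbf M^{25/96}\le\tau^{-2}f(|M|)\,\mathbf A^{1/2}\big(\mathbf N^{2/3}+\mathbf M^{5/12}\big).
\end{equation}

\subsection*{The sum over $\ba$}

\begin{lem}\label{lem:shiu}
Let $\nu$ stand for either $n$ or $M$. Let $e,r$ be positive integers and $y,z\ge1$. The sum of $f(|M|)$ over those $\ba$ in \eqref{eq:sizes} with
\[
M\ne0,\qquad e\mid a_0,\qquad|a_0|\ll A_0/y,\qquad r\mid\nu,\qquad|\nu|\ll A_0^3/z
\]
is $\ll\tau^{-\epsilon}A_0^4\cL^{C}(eyrz)^{-1+\epsilon}$, where $C$ may depend on $\epsilon$.
\end{lem}

\begin{proof}
There are $O(A_0^4/(eyrz))$ pairs $(a_0,\nu)$. Each determines $n$, and so comes from $O(B^\epsilon)$ vectors $\ba$. Since $f(|M|)\ll B^\epsilon$, this proves the lemma unless $rz\le B^{1/4}$ and $\tau\ge B^{-1/6}$. We now assume both. In particular $A_2\gg B^{1/2}$.

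Fix $a_0,a_1,a_2$. Then $a_3$ lies in an arithmetic progression with difference $r'=r/(r,a_1a_2)$ and $O(J)$ terms, where
\[
J=\frac{A_3}{rz}\,w\gg B^{3/4},\qquad w=(r,a_1a_2)\min\Big(z,\frac{A_1A_2}{|a_1a_2|}\Big).
\]
So $M$ lies in a progression with difference $q=|a_1a_2|r'$, along which $g=(M,q)$ is constant. Each prime factor of $g$ divides $r$ or $(a_0,a_1a_2)$. We have $f(|M|)\le3^{\omega(g)}f_g(|M|/g)$, where $f_g$ is $f$ redefined to be $1$ on the powers of primes dividing $g$.

Shiu's theorem \cite{shiu} says the following for a multiplicative function with $0\le f_g(p^l)\le3$ and a fixed $\alpha>0$. Its sum over a reduced class modulo $k$ in $(x-x',x]$ is
\[
\ll\frac{x'}{\phi(k)\log x}\exp\Big(\sum_{p\le x,\ p\nmid k}\frac{f_g(p)}p\Big),
\]
provided that $x^{\alpha}<x'\le x$ and $k<x'^{\,1-\alpha}$. We apply it to $|M|/g\ll B^3$, separately for each sign of $M$, with $k=q/g$ and $x'\asymp Jk$. The sum over $a_3$ is then
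\[
\ll3^{\omega(g)}J\cL^C\mathcal E,\qquad\mathcal E=\exp\Big(\sum_{p\le B}\frac{\lambda(p)}p\Big),
\]
where $\lambda(p)=f(p)-1$ if $p\nmid3a_1a_2$, and $\lambda(p)=0$ otherwise. The sum of $3^{\omega(g)}$ over $a_0$ is
\[
\ll\frac{(er)^\epsilon A_0}{ey}\prod_{p\mid a_1a_2}(1+2/p)\ll\frac{(er)^\epsilon A_0\cL^2}{ey}.
\]

It remains to show that $w\mathcal E$ has mean $\ll(rz)^\epsilon\cL^C$ over $a_1,a_2$. We have $w\le rz$ and $w\le z^\epsilon\prod_{i=1,2}(r,a_i)(A_i/|a_i|)^{1-\epsilon}$. So $w^{1+\epsilon}$ has mean $\ll(rz)^{2\epsilon}$. By H\"older's inequality it suffices to show that $\mathcal E^l$ has mean $\ll\cL^{O(l)}$ over $a_2$, for each fixed integer $l\geq1$.

Put $B'=B^{1/\cL^2}$. The primes above $B'$ contribute a factor $\cL^{O(l)}$, so
\[
\mathcal E^l\ll\cL^{O(l)}\prod_{l<p\le B'}\Big(1+\frac{l\lambda(p)}p\Big)=\cL^{O(l)}\sum_m\frac{l^{\omega(m)}\lambda(m)}m.
\]
Here $m$ runs over the squarefree products of these primes. By Rankin's trick with exponent $1/\log B'$, the terms $m>B^{1/10}$ add up to $\ll\exp(-\cL^2/10)(\log B)^{O(l)}\ll1$. For $1<m\le B^{1/10}$, the function $a_2\mapsto\lambda(m)$ has period $m$ and mean zero. As $A_2\gg B^{1/2}$, these terms contribute $O(1)$ to the mean.
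\end{proof}

We can now sum \eqref{eq:weight} over $\ba$. In Lemma \ref{lem:shiu} take $e=(a_0)_S$ and $r=\nu_S$, and let $y\asymp A_0/|a_0|$ and $z\asymp A_0^3/|\nu|$ be powers of two. For small fixed $\epsilon$, the sums over $y$ and $z$ converge geometrically.

For the term $\mathbf M^{5/12}$, the integer $r$ is squarefull and every prime factor of $e$ divides $r$. The remaining sum is $\sum e^{-1/2+\epsilon}r^{-7/12+\epsilon}$. For the term $\mathbf N^{2/3}$, note that a prime $p\in S$ divides $a_0$ if and only if it divides $n$, and that then $p^2\mid n$. So $r$ is squarefull and has the same prime factors as $e$. The remaining sum is $\sum e^{-1/2+\epsilon}r^{-1/3+\epsilon}$. Both sums have Euler factors $1+O(p^{-7/6+3\epsilon})$, and so converge.

The number of pairs $(d,\mathcal H)$ with given $s_1,s_2,s_3$ is therefore
\[
\ll\tau^{-2-\epsilon}A_0^4\cL^C=\tau^{2-\epsilon}X\cL^C\ll s_1X\cL^C.
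\]
By \eqref{eq:sizes} there are $O(\log^2(2+s_1^{-1}))$ choices of $s_2,s_3$ for each $s_1\ll1$. Summing over $s_1$ proves Theorem \ref{thm:moment}. \qed

\section{Remarks}

The second sum in Theorem \ref{thm:sextic} counts the pairs in which one cubic field is pure. These fields therefore make up a positive proportion of the total. Their logarithm comes from a double pole for each pair of resolvents, whereas for the other fields it comes from the sum over $d$. Shankar and Thorne \cite{st} found the same phenomenon for cubic fields ordered by the product of their ramified primes.

Our proof does not cover the last solvable sextic group, $C_3^2\rtimes C_4$. There the module that replaces $T_\chi$ is irreducible. The dual terms are then governed by the $3$-torsion of cyclic quartic fields, about which Theorem \ref{thm:moment} says nothing.

Finally, we do not obtain a second main term of order $X^{1/2}$. The classes with $m(x)$ bounded can already contribute to that order, and for them we have used only an upper bound for the sum of $h(\chi_1)h(\chi_2)$.

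\end{document}
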